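\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thmm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{{\bf 1}}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\pf}{\noindent{\bf Proof:}\ }
\newcommand{\qed}{\mbox{ $\square$}\medskip}
\begin{document}

\begin{center}
{\Large\bf Quantum Galois theory and higher genus partition functions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We characterize the fixed-point subalgebras of a self-dual vertex operator algebra without reference to any group. We also prove that a holomorphic vertex operator algebra is determined by its partition functions, and that the same holds within the class of unitary vertex operator algebras.
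\end{abstract}

\section{Introduction}

Quantum Galois theory starts from a simple vertex operator algebra (VOA) $V$ and a group $G$ of automorphisms, and compares the subgroups of $G$ with the sub VOAs between $V^G$ and $V$. It was initiated by Dong and Mason [DM1]. The correspondence was proved for finite groups in [HMT], for compact abelian groups in [DLM1] and for compact Lie groups in [DM2]. There are later versions for vertex algebras [DRY] and for reductive groups [CGG].

In all of these results the group is given in advance. For fields, one can tell from an extension itself whether it is Galois. For VOAs there is a numerical test for rational subalgebras of finite index (see [FT]), but we know of no general test. Nor do we know of a general description of $V^{\Aut(V)}$, the bottom of the correspondence. We supply both here. The same method solves a reconstruction problem which goes back to Friedan and Shenker [FS].

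Call a VOA {\em self-dual} if $V=\bigoplus_{n\ge0}V_n$ with $V_0=\C\1$ and $V$ has a nondegenerate invariant bilinear form. Such a $V$ is simple, and the form is symmetric and unique once $(\1,\1)=1$ [FHL], [L]. If $e_i,e^i$ are dual bases of $V_n$, put
$$\Omega_n=\sum_i e_i\otimes e^i .$$
The {\em Casimir vectors} of $V$ are the vectors $\sum_i (e_i)_m e^i$, for $n\ge0$ and $m\in\Z$ (cf.\ [M], [H\"o]). Let $P(V)$ be the vertex subalgebra which they generate. Every automorphism fixes $P(V)$ pointwise.

Put $V_{\le N}=\bigoplus_{n\le N}V_n$ and $O_N=\prod_{n\le N}O(V_n)$. A {\em closed reductive subgroup} of $\Aut(V)$ is one of the form $\varprojlim G_N$, where the $G_N\subset O_N$ are reductive algebraic groups and the restriction maps are onto. For finitely generated $V$ the group $\Aut(V)$ is algebraic [DG], and this is the usual notion. We call $V$ {\em unitary} if it has an antilinear involutive automorphism $\theta$ such that the form is positive definite on the fixed points of $\theta$ [DL]. Unitary sub VOAs are those stable under $\theta$, and unitary automorphisms are those commuting with $\theta$. As usual, $o(v)$ is the weight-preserving mode of $v$.

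\begin{thmm}\label{t1} Let $V$ be a self-dual VOA.

(A) The map $G\mapsto V^G$ is a bijection from the closed reductive subgroups of $\Aut(V)$ onto the simple sub VOAs which contain the Casimir vectors.

(B) A simple sub VOA $U$ is of this form if and only if
$$\tr_{V_n}o(v)=0\qquad\mbox{for all $v\in U^\perp$ and all $n$.}$$

(C) If $V$ is unitary, then $K\mapsto V^K$ is a bijection from the closed subgroups of the compact group of unitary automorphisms onto the unitary sub VOAs which contain the Casimir vectors.
\end{thmm}

The trace condition is obviously necessary. The point is that it produces the automorphisms. No assumption of rationality, finite index or finite generation is made.

A self-dual VOA is {\em strongly rational} if it is rational and $C_2$-cofinite. It is {\em holomorphic} if, in addition, it is its own unique irreducible module.

\begin{thmm}\label{t2} If $V$ is unitary or holomorphic, then $P(V)$ is simple, $\Aut(V)$ is reductive, and
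$$V^{\Aut(V)}=P(V).$$
\end{thmm}

For example, the Monster invariants in the moonshine module are generated by the Casimir vectors.

For $t=\sum a^1\otimes\cdots\otimes a^k\in V^{\otimes k}$ write
$$Y(t)=\sum Y(a^1,z_1)\cdots Y(a^k,z_k)\1 .$$
The {\em genus $g$ partition function} of $V$ is the formal series
\begin{equation}\label{Zg}
Z_g(V)=\sum_{n_1,\dots,n_g\ge0}\big(\1,Y(\Omega_{n_1}\otimes\cdots\otimes\Omega_{n_g})\big)\,q_1^{n_1}\cdots q_g^{n_g}.
\end{equation}
Its coefficients are rational functions of $z_1,\dots,z_{2g}$. It is the vacuum amplitude of a sphere with $g$ handles attached at these points [TW]. Friedan and Shenker proposed that a conformal field theory can be recovered from such amplitudes.

\begin{thmm}\label{t3} Let $V$ and $W$ be self-dual VOAs with $Z_g(V)=Z_g(W)$ for all $g\ge1$. Then $V\cong W$ in each of the following cases:

(A) $V$ and $W$ are unitary;

(B) $V$ is holomorphic;

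(C) $V$ is unitary and strongly rational.
\end{thmm}

In (B) and (C) nothing further is assumed about $W$, not even its central charge. Some hypothesis is needed in Theorems \ref{t2} and \ref{t3}, as an example in Section 6 shows.

The closest earlier work is the following. Gaberdiel and Volpato [GV] recovered the current algebra of a meromorphic theory from its partition functions. Codogni and Shepherd-Barron [CS] showed that theta series on Jacobians of large genus separate even unimodular lattices, which is the lattice case of (B). Carpi and Codogni [CC] study the partition functions of holomorphic VOAs as Teichm\"uller modular forms and attach a subalgebra $PV$ to them; our notation is modeled on theirs. They treat reconstruction for central charge $24$ and $V_1\neq0$ by means of the classification.

Our proofs rest on one observation: a subalgebra which contains the Casimir vectors is closed under every contraction of the structure constants of $V$ (Section 2). We then argue with representative functions, as in [DM2]. The principle that a contraction-closed algebra of tensors consists of the invariants of a group is due to Schrijver [S] for compact groups and to Derksen and Makam [DeM] for reductive groups. We prove the version that we need. The holomorphic case also requires a degeneration (Section 4) and two counts of modular forms (Section 5).

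\section{Some facts about tensors and vertex operators}

In Section 4 we meet an algebra which need not have a conformal vector. So in Sections 2--4 we allow $V$ to be a {\em self-dual M\"obius algebra}. This is a vertex algebra $V=\bigoplus_{n\ge0}V_n$, with $\dim V_n<\infty$ and $V_0=\C\1$, which carries operators $L(0),L(\pm1)$ obeying the usual $sl_2$ and covariance relations, and a nondegenerate symmetric invariant form with $(\1,\1)=1$. Invariance means that for $a\in V_n$,
\begin{equation}\label{inv}
(a_mb,c)=(-1)^n\sum_{j\ge0}\frac1{j!}\big(b,(L(1)^ja)_{2n-m-2-j}\,c\big).
\end{equation}
The operator $L(1)$ is adjoint to $L(-1)$, so $L(1)V_1=0$. Subalgebras are understood to be $sl_2$-stable, and isomorphisms to be graded isometries.

For VOAs this is the usual notion of isomorphism. Indeed, let $a$ be the difference of two conformal vectors $\omega,\omega'$ with the same $L(0),L(\pm1)$. Then $a_0=a_1=a_2=0$ and $a_3\omega\in\C\1$, so skew symmetry gives $2a=\omega_1a=0$.

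For $a\in V_n$ put $a^*=(-1)^n\sum_j\frac1{j!}(L(1)^ja)_{2n-1-j}$. This operator lowers weights by $n$, and (\ref{inv}) gives
\begin{equation}\label{star}
a^*c=(a,c)\1\qquad(c\in V_{\le n}).
\end{equation}
The radical of the form on a subalgebra $U$ is a proper ideal of $U$. If it is zero, then (\ref{star}) shows that every nonzero ideal of $U$ contains $\1$. So $U$ is simple if and only if the form is nondegenerate on $U$.

The first lemma is essentially Lemma 3.1 of [DM1].

\begin{lem}\label{inj} The map $t\mapsto Y(t)$ is injective on $V^{\otimes k}$.
\end{lem}

\pf Suppose that $\sum_iY(a^i,z)b^i=0$, where the $b^i$ are homogeneous and linearly independent and $b^1$ has the largest weight $n$. By locality, the relation persists when one mode is applied to all of the $b^i$. Choose $a\in V_n$ with $(a,b^i)=\delta_{i1}$ and apply $a^*$. We get $Y(a^1,z)\1=0$, so $a^1=0$. Repeating this, we see that $V\otimes V\to V((z))$ is injective.

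Now let $t=\sum a^i\otimes t_i$ with the $a^i$ linearly independent. If $Y(t)=0$, the last paragraph shows that every coefficient of each $Y(t_i)$ vanishes. The lemma follows by induction on $k$. \qed

It will be useful to treat two algebras at once. Let $A$ denote either $V$ or a direct sum $V\oplus W$ of two self-dual M\"obius algebras. Put $T^k=V^{\otimes k}$ or $T^k=V^{\otimes k}\oplus W^{\otimes k}$ accordingly, and identify $T^0$ with $A_0$. In the second case everything is defined componentwise, including $\Omega_n$, the Casimir vectors and $Y(t)$. Consider the following operations on tensors:

\medskip
(O1) permutation of the factors;

(O2) tensor product;

(O3) replacement of the first two factors $a\otimes b$ by $a_mb$, for some $m\in\Z$;

(O4) application of $L(0)$ or $L(\pm1)$ to one factor;

(O5) contraction of the first two factors by the form.

\medskip\noindent
A {\em system} is a family of subspaces $\T^k\subset T^k$, $k\ge0$, which contains every $\Omega_n$ and is closed under (O1)--(O5). By (O4) it is graded by the weights of the separate factors. It contains the {\em structure tensors}
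$$\sum_{i,j}e_i\otimes f_j\otimes(e^i)_mf^j,$$
which are obtained from the $\Omega_r\otimes\Omega_s$ and represent the trilinear forms $(a_mb,c)$. Let $\D(A)$ be the smallest system.

For a subspace $Q\subset A$, call a tensor $t$ {\em $Q$-good} if all coefficients of $Y(t)$ lie in $Q$.

\begin{lem}\label{good}
(a) For every subspace $Q$, (O1) and (O3) preserve $Q$-goodness.

(b) If $Q$ is a subalgebra which contains the Casimir vectors, then there is a system with $\T^1=Q$.

(c) $P(A)$ is $sl_2$-stable, $\D(A)^1=P(A)$, and $\D(A)^0\subset P(A)$.
\end{lem}

\pf (a) After multiplication by a power of $\prod_{i<j}(z_i-z_j)$, the series $Y(t)$ does not depend on the order of the fields. Multiplication by a nonzero polynomial is injective on $(A/Q)((z_1))\cdots((z_k))$. This proves the assertion about (O1). For (O3) we use
$$(a_mb)_n=\sum_{j\ge0}(-1)^j\binom mj\big(a_{m-j}b_{n+j}-(-1)^mb_{m+n-j}a_j\big).$$
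It expresses each new coefficient as a finite combination of coefficients of $Y(t)$ and $Y(t')$, where $t'$ is $t$ with its first two factors exchanged.

(b), (c) Let $Q$ be a vertex subalgebra which contains the Casimir vectors, not yet assumed to be $sl_2$-stable. If $t$ is good and $u\in Q$, then $u\otimes t$ is good, and so $t\otimes u$ is good by (a). Setting the last variable equal to zero, we see that the product of fields attached to $t$ maps $Q$ into $Q$. Hence (O2) preserves goodness. So does the application of $L(-1)$ to one factor, since it differentiates $Y(t)$. The tensor $\Omega_n$ is good because
$$Y(\Omega_n)=e^{z_2L(-1)}\sum_iY(e_i,z_1-z_2)e^i .$$

Let $\T^k$ consist of those $t$ for which the $(sl_2)^{\oplus k}$-module generated by $t$ contains only good tensors. This family is closed under (O1), (O2) and (O4). It is closed under (O3) because $L(j)(a_mb)$, for $|j|\le1$, is a combination of $a_mL(j)b$ and of terms $(L(i)a)_{m'}b$ with $|i|\le1$. If $s$ is a contraction of $t\in\T^k$, then by (\ref{star}) the tensor $\1\otimes s$ is obtained from $t$ by (O3), (O4) and linear combinations. Hence $s\in\T^{k-2}$. Finally,
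$$(L(1)\otimes1)\Omega_n=(1\otimes L(-1))\Omega_{n-1},$$
and likewise with the factors exchanged. So the good tensors $(L(-1)^i\otimes L(-1)^j)\Omega_n$ span an $(sl_2)^{\oplus2}$-module, and $\Omega_n\in\T^2$.

Thus $\T$ is a system, and $\T^1$ is the largest $sl_2$-stable subspace of $Q$. This proves (b). Taking $Q=P(A)$ gives $\D(A)^0,\D(A)^1\subset P(A)$. Conversely, $\D(A)^1$ is a vertex subalgebra which contains the Casimir vectors. \qed

\begin{lem}\label{trace} An $sl_2$-stable subspace $S\subset V$ is orthogonal to all Casimir vectors if and only if $\tr_{V_n}o(v)=0$ for all $v\in S$ and all $n$.
\end{lem}

\pf Since $L(1)V_1=0$, both $V$ and $S$ are spanned by their quasi-primary vectors and the derivatives of these. Let $p_i,p^i$ be dual bases of the quasi-primary subspace of $V_n$, and put $\Omega'_n=\sum p_i\otimes p^i$. Then $\Omega_n-\Omega_n'$ is a linear combination of the tensors $(L(-1)^{n-j}\otimes L(-1)^{n-j})\Omega'_j$ with $j<n$.

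Let $v,a,b$ be quasi-primary, with $a$ and $b$ of the same weight. By $sl_2$-covariance, every three-point coefficient of derivatives of $v,a,b$, taken in any order, is a multiple of $(o(v)a,b)$. The factor depends only on the weights and indices. For $v,a,b$ themselves, the coefficient allowed by the weights is $\pm(o(v)a,b)$.

Put $\gamma_n(v)=\sum_i(o(v)p_i,p^i)$. It follows that $\tr_{V_n}o(v)$ has the form $\gamma_n(v)+\sum_{j<n}c_j\gamma_j(v)$. Up to sign, the pairing of $v$ with the Casimir vector of the same weight formed from $V_n$ has this form too. For derivatives of $v$, both quantities are linear combinations of the $\gamma_j(v)$. So both conditions say that $\gamma_n(v)=0$ for all $n$ and all quasi-primary $v\in S$. \qed

\section{Proof of Theorem 1}

We use four standard facts, for which see [PV].
\begin{itemize}
\item The first fundamental theorem for orthogonal groups. Every $O_N$-equivariant linear map between tensor powers of $V_{\le N}$ is built from weight projections, permutations, contractions and the $\Omega_n$. Consequently the polynomial invariants of a tuple of tensors are spanned by complete contractions.
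\item Two points have the same invariants exactly when the closures of their orbits meet.
\item Matsushima's criterion: $O_N/H$ is affine exactly when $H$ is reductive.
\item A reductive subgroup of $O_N$ is the stabilizer of its invariant tensors.
\end{itemize}
For a system $\T$ in $V$, let $\T_N$ denote its part in the tensor powers of $V_{\le N}$.

\begin{prop}\label{tann} Let $\T$ be a system in $V$ such that the form is nondegenerate on $\T^1$.

(a) There is a closed reductive subgroup $G$ of $\Aut(V)$ with $\T^k=(V^{\otimes k})^G$ for all $k$.

(b) For each $N$ there is a finite subset of $\T_N$ such that every finite tuple in $\T_N$ which contains it has a closed $O_N$-orbit.
\end{prop}

\pf We first show that the form is nondegenerate on every $\T^k$. Let $t\in\T^k$ be homogeneous in each factor and orthogonal to $\T^k$. A coefficient of $Y(t)$ has the form $\mu(t)$, where $\mu$ is an iterated product, and it lies in $\T^1$. For $u\in\T^1$ we have $(\mu(t),u)=(t,t')$, where
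$$t'=\sum e_{i_1}\otimes\cdots\otimes e_{i_k}\,\big(\mu(e^{i_1}\otimes\cdots\otimes e^{i_k}),u\big).$$
This tensor is built from $u$ and the $\Omega_n$ by (O1)--(O5), so it lies in $\T^k$. Hence $\mu(t)$ is orthogonal to $\T^1$, and is zero. Lemma \ref{inj} gives $t=0$.

Fix $N$, and let $G_N\subset O_N$ be the pointwise stabilizer of $\T_N$. For $t,x\in V_{\le N}^{\otimes k}$ define the representative function $f_{t,x}(g)=(gt,x)$ on $O_N$. Let $B$ be the span of the $f_{t,x}$ with $t\in\T_N$. By (O2), $B$ is a subalgebra of $\C[O_N]^{G_N}$. It is stable under left translations.

Every equivariant map $V_{\le N}^{\otimes k}\to\C[O_N]$ has the form $x\mapsto f_{t,x}$ for a unique $t$. We claim that
\begin{equation}\label{frob}
\mbox{the image of this map lies in $B$ if and only if $t\in\T_N$.}
\end{equation}
Suppose that the image lies in $B$. By complete reducibility the map can be written as $x\mapsto\sum_jf_{t_j,\alpha_jx}$, where $t_j\in\T_N$ and the $\alpha_j$ are equivariant maps between tensor powers. Then $t=\sum_j\alpha_j^*t_j$, which lies in $\T_N$ by the first fundamental theorem. The converse is clear.

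Next, $B$ has no stable ideals other than $0$ and $B$. Every irreducible $O_N$-module occurs in a tensor power of $V_{\le N}$. So by (\ref{frob}), a nonzero stable ideal contains all the $f_{t,x}$ for some nonzero $t\in\T_N^k$. Choose $t'\in\T^k_N$ with $(t,t')=1$. If $x_i,x^i$ are dual bases, then the ideal contains $\sum_if_{t,x_i}f_{t',x^i}=1$.

For a finite tuple $\Sigma$ in $\T_N$, let $X_\Sigma$ be the closure of its orbit. The coordinate ring $B_\Sigma$ of $X_\Sigma$ is the subalgebra generated by the $f_{t,x}$ with $t\in\Sigma$. Choose $\Sigma$ with stabilizer $G_N$, and let $\mathfrak a\ne0$ be the ideal of the complement of the open orbit in $X_\Sigma$. Then $\mathfrak aB=B$, so $\mathfrak aB_{\Sigma'}=B_{\Sigma'}$ for all sufficiently large $\Sigma'\supset\Sigma$.

For such $\Sigma'$, the projection $X_{\Sigma'}\to X_\Sigma$ takes its values in the open orbit. So every orbit in $X_{\Sigma'}$ has dimension at least $\dim O_N/G_N=\dim X_{\Sigma'}$. Hence $X_{\Sigma'}$ is the single orbit $O_N/G_N$. This proves (b). It also shows that $G_N$ is reductive and that $B=\C[O_N]^{G_N}$. By (\ref{frob}), $\T_N$ consists of all the $G_N$-invariant tensors.

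The image of $G_{N+1}$ in $O_N$ is reductive and has the same invariant tensors as $G_N$, so it equals $G_N$. Thus $G=\varprojlim G_N$ maps onto each $G_N$, and $\T^k=(V^{\otimes k})^G$. Since $G$ fixes $\1$ and the structure tensors, it consists of automorphisms. \qed

We can now prove Theorem \ref{t1}. Let $G$ be closed and reductive. Then $V^G$ contains the Casimir vectors. It is orthogonal to the other isotypic components of $V$, so it is nondegenerate and hence simple. By Lemma \ref{inj}, a tensor is $G$-invariant exactly when it is $V^G$-good. So $V^G$ determines the invariant tensors of $G$, and therefore determines $G$.

Conversely, let $U$ be a simple sub VOA which contains the Casimir vectors. Lemma \ref{good}(b) provides a system with $\T^1=U$, and Proposition \ref{tann} gives $U=V^G$. This proves (A). Part (B) follows from (A) and Lemma \ref{trace} with $S=U^\perp$.

For (C), the elements of $O_N$ which commute with $\theta$ form a compact real form of $O_N$. Zariski closure is a bijection from its closed subgroups onto the algebraic subgroups of $O_N$ which are normalized by $\theta$. These subgroups are reductive, and the bijection preserves invariants and is compatible with restriction from $N+1$ to $N$. So the closed subgroups of unitary automorphisms correspond to the closed reductive subgroups $G$ with $\theta G\theta=G$. By (A), this condition says that $V^G$ is $\theta$-stable. Since every $\theta$-stable subalgebra is nondegenerate, (C) follows. \qed

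Suppose that $P(V)$ is simple, and apply Proposition \ref{tann} to $\D(V)$. Every automorphism fixes $\D(V)$, so the resulting group is all of $\Aut(V)$. By Lemma \ref{good}(c) we obtain:
\begin{equation}\label{bottom}
\mbox{if $P(V)$ is simple, then $\Aut(V)$ is reductive and $V^{\Aut(V)}=P(V)$.}
\end{equation}
If $V$ is unitary, then $\theta$ fixes each $\Omega_n$. Hence $P(V)$ is $\theta$-stable, and therefore simple. This proves the unitary case of Theorem \ref{t2}.

\section{Partition functions}

The first result of this section contains Theorem \ref{t3}(A).

\begin{prop}\label{rec} If $P(V)$ and $P(W)$ are simple and $Z_g(V)=Z_g(W)$ for all $g$, then $V\cong W$.
\end{prop}

\pf Put $A=V\oplus W$, and let $Q$ consist of the pairs $(a,b)\in A$ with $(\1,a)=(\1,b)$. The hypothesis says that all the tensors $\Omega_{n_1}\otimes\cdots\otimes\Omega_{n_g}$ are $Q$-good. Every iterated product of Casimir vectors arises from one of these by (O1) and (O3). So $P(A)\subset Q$ by Lemma \ref{good}(a). By Lemma \ref{good}(c), $\D(A)^0$ is the diagonal of $\C^2$. In other words, a complete contraction of elements of $\D(A)$ has the same value in $V$ as in $W$.

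Contracting $\Omega_n$ gives $\dim V_n=\dim W_n$, and we identify $V_n$ with $W_n$ isometrically. The two projections map $\D(A)$ onto $\D(V)$ and $\D(W)$. Fix $N$ and take finitely many pairs $(t_i,t_i')$ in $\D(A)_N$. By the first fundamental theorem, the tuples $(t_i)$ and $(t_i')$ have the same $O_N$-invariants. If we take enough pairs, both orbits are closed by Proposition \ref{tann}(b), and so they coincide.

As $O_N$ is Noetherian, it follows that
$$X_N=\{g\in O_N\mid gt=t'\mbox{ for all }(t,t')\in\D(A)_N\}$$
is nonempty. It is a coset of the stabilizer $G_N$ of $\D(V)_N$. Since $G_{N+1}\to G_N$ is onto, so is $X_{N+1}\to X_N$. An element of $\varprojlim X_N$ is a graded isometry which carries the vacuum and the structure tensors of $V$ to those of $W$. \qed

When $P(V)$ is not simple, we can remove its radical by a degeneration.

\begin{prop}\label{deg} There are an ordered abelian group $\Gamma$ and a decreasing filtration $F^\gamma$, $\gamma\in\Gamma$, of $V$ by graded subspaces such that:

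(a) $(F^\gamma)_mF^\delta\subset F^{\gamma+\delta}$, and $\gr V=\bigoplus_\gamma F^\gamma/F^{>\gamma}$ is a self-dual M\"obius algebra for the induced products and form, with $\dim(\gr V)_n=\dim V_n$;

(b) $P(V)\subset F^0$, $P(\gr V)$ is simple, and $Z_g(\gr V)=Z_g(V)$ for all $g$.
\end{prop}

\pf Let $I$ be the radical of $P(V)$. Fix $N$. Let $s$ be the tuple of structure tensors in weights at most $N$, and let $u$ be a homogeneous basis of $I\cap V_{\le N}$. By Lemma \ref{good}(c), a complete contraction of these tensors which involves some $u_i$ has the form $(u_i,p)$ with $p\in P(V)$. It therefore vanishes. So $(s,u)$ and $(s,0)$ have the same invariants, and the closure of the orbit of $(s,u)$ meets the closed invariant subspace $\{u=0\}$.

The Hilbert--Mumford criterion, in the form [K, Theorem 1.4], says that such a closed invariant set is reached as a limit along a one-parameter subgroup. So there is $\lambda_N:\C^*\to O_N$ such that, as $\epsilon\to0$, $\lambda_N(\epsilon)s$ has a limit and $\lambda_N(\epsilon)u\to0$. Let $F_N^j$ be the sum of the weight spaces of $\lambda_N$ of weight at least $j$. Within $V_{\le N}$ we then have
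\begin{equation}\label{filt}
(F_N^j)^\perp=F_N^{1-j},\qquad (F_N^j)_mF_N^l\subset F_N^{j+l},\qquad I\subset F_N^1,\qquad \1\in F^0_N .
\end{equation}
The second relation holds because the structure tensors have only nonnegative weights under $\lambda_N$.

Choose a nonprincipal ultrafilter on the positive integers, and let $\Gamma$ be the corresponding ultrapower of $\Z$. For $\gamma=(\gamma_N)\in\Gamma$, define $F^\gamma\cap V_n$ to be the limit of $F_N^{\gamma_N}\cap V_n$ along the ultrafilter. The limit is taken in the compact space of subspaces of $V_n$. The relations (\ref{filt}) are closed conditions, so they hold for the $F^\gamma$.

The filtration of $V_n$ has $\dim V_n$ jumps, counted with multiplicity. They occur at the classes in $\Gamma$ of the ordered weights of $\lambda_N$ on $V_n$. The filtration is stable under $L(-1)$, since $L(-1)a=a_{-2}\1$, and hence under its adjoint $L(1)$. The form induces a perfect pairing between the degrees $\gamma$ and $-\gamma$ of $\gr V$. This proves (a).

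If the basis $e_i$ is adapted to the filtration, then so is $e^i$, with the opposite degrees, and their symbols are dual bases in $\gr V$. So the Casimir vectors lie in $F^0$, their images are the Casimir vectors of $\gr V$, and the series (\ref{Zg}) are unchanged. The resulting surjection $P(V)\to P(\gr V)$ preserves the form and kills $I$. Hence $P(\gr V)\cong P(V)/I$ is nondegenerate. \qed

To undo the degeneration we use the following theorem of Han [Ha, Theorem 1.1]: every derivation of a strongly rational VOA has the form $a_0$ for some $a$ of weight one.

\begin{lem}\label{split} If $\gr V$ is isomorphic to a strongly rational VOA, then $V\cong\gr V$.
\end{lem}

\pf The degrees which occur in $\gr V$ generate a countable torsion-free group. Choose an injective homomorphism $\alpha$ from this group to $\C$, and let $D$ act on the degree $\gamma$ part of $\gr V$ as $\alpha(\gamma)$. The maps $e^{sD}$ are graded isometric automorphisms, so they fix the conformal vector. By Han's theorem $D=\xi_0$ with $\xi$ of weight one. We may replace $\xi$ by its component of degree $0$.

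Lift $\xi$ to $x\in F^0\cap V_1$. Then $x_0$ is a skew derivation of $V$ which preserves the weights and the filtration, and it induces $D$. Its generalized eigenspace for $\alpha(\gamma)$ lies in $F^\gamma$ and maps isomorphically onto $F^\gamma/F^{>\gamma}$. These eigenspaces are compatible with the products and the form, so they give the required isomorphism. \qed

Suppose now that $V$ is strongly rational, $P(V)$ is simple, and $W$ has the same partition functions as $V$. Propositions \ref{rec} and \ref{deg} give $\gr W\cong V$, and then Lemma \ref{split} gives $W\cong V$. This proves Theorem \ref{t3}(C). It also reduces Theorem \ref{t3}(B) to the holomorphic case of Theorem \ref{t2}.

\section{The holomorphic case}

Let $\M_k$ be the space of holomorphic modular forms of weight $k$ for $SL_2(\Z)$. Put $q=e^{2\pi i\tau}$ and $x=e^z$. Let $\Phi=\exp(\sum_{j>0}c_jL(j))$ be the operator which implements the change of variable $z\mapsto e^z-1$. It satisfies
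\begin{equation}\label{coord}
\Phi\, Y(a,z)\,\Phi^{-1}=Y(x^{L(0)}\Phi a,x-1),
\end{equation}
and the same formula holds for intertwining operators [Z], [Hu]. For a self-dual VOA of central charge $c$ define
$$Z(v)=\eta(\tau)^c\,\tr\, o(\Phi v)\,q^{L(0)-c/24},$$
where the trace is taken on the VOA itself. By Zhu's theorem [Z], [DLM2], a holomorphic VOA has the following property:

\medskip
(M)\quad $c\in8\Z$, and $Z(v)\in\M_{k+c/2}$ for every $v$ of weight $k$.
\medskip

We will prove the converse.

\begin{prop}\label{conv} A self-dual VOA $W$ with property (M) is holomorphic.
\end{prop}

Assume this for the moment, and let $V$ be holomorphic. We first check that $\omega\in P(V)$. Let $v\in V_2$ be orthogonal to $P(V)$. We have $\Phi v=v+\frac12L(1)v-\frac1{12}(v,\omega)\1$, so Lemma \ref{trace} gives
$$Z(v)=-\tfrac1{12}(v,\omega)Z(\1).$$
The two sides have different modular weights, so $(v,\omega)=0$. Thus $\omega\in P(V)$.

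Now take the filtration of Proposition \ref{deg}. Then $\omega\in F^0$, and its image is a conformal vector of $\gr V$ with the same central charge. Let $\bar v\in\gr V$ have degree $\gamma$. If $\gamma\ne0$, then $Z(\bar v)=0$. If $\gamma=0$, then $Z(\bar v)=Z(v)$ for any lift $v\in F^0$. So $\gr V$ has property (M), and it is holomorphic by Proposition \ref{conv}. Lemma \ref{split} gives $V\cong\gr V$, so $P(V)$ is simple. In view of (\ref{bottom}), this completes the proofs of Theorems \ref{t2} and \ref{t3}.

\medskip
It remains to prove Proposition \ref{conv}. Let $\wp$ be the Weierstrass function of the lattice $2\pi i(\Z+\Z\tau)$. With $s=e^{z/2}-e^{-z/2}$ we have
\begin{equation}\label{wp}
\wp=\frac1{12}+\frac1{s^2}+\sum_{n\ge1}q^n\sum_{d|n}d\,(x^d-2+x^{-d}).
\end{equation}
Let $C_2(W)$ be the span of the vectors $a_{-2}b$.

\begin{lem}\label{gen} If $N>c/4$, then $W_N\subset C_2(W)+L(-2)W$.
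\end{lem}

\pf Let $0\ne\varphi\in W_N$ be orthogonal to the right side. Then $\varphi$ is primary, so $\Phi\varphi=\varphi$. If $a$ and $b$ are homogeneous of total weight less than $N$, then the weight $N$ part of $Y(a,z)b$ lies in $C_2(W)$. By skew symmetry and (\ref{inv}), it follows that
\begin{equation}\label{van}
(Y(\varphi,x)b,a)=0\qquad\mbox{if }{\rm wt}\,a+{\rm wt}\,b<N .
\end{equation}
Choose $t\in W_N$ with $(\varphi,t)=1$, and put
$$F(z,\tau)=\eta^c\,\tr\,Y(x^N\varphi,x)Y(\Phi t,1)\,q^{L(0)-c/24}.$$
By Zhu's recursion [Z, Section 4.3], this series is the expansion, for $1<|x|<|q|^{-1}$, of a linear combination of $1$, $\wp$ and the derivatives of $\wp$. Its Laurent series at $z=0$ is $Z(Y(\varphi,z)t)$. By (M), the coefficients of the linear combination are modular forms, and $F$ transforms with weight $2N+c/2$. Therefore the product over the three half periods,
$$\Psi(\tau)=F(\pi i,\tau)\,F(-\pi i\tau,\tau)\,F(\pi i-\pi i\tau,\tau),$$
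lies in $\M_{6N+3c/2}$.

The constant term of $F$ as a series in $q$ is the vacuum two-point function $(-1)^Nx^N(x-1)^{-2N}$. This is nonzero at $x=-1$, so the first factor of $\Psi$ is nonzero. The other two factors are its transforms under $SL_2(\Z)$, so $\Psi\ne0$.

In those two factors $x=\pm q^{-1/2}$. A pair of intermediate states $a,b$ in the trace then contributes a multiple of $q^{({\rm wt}\,a+{\rm wt}\,b)/2}$. By (\ref{van}), each of the two factors is $O(q^{N/2})$, so $\Psi=O(q^N)$. A nonzero element of $\M_k$ vanishes at $q=0$ to order at most $k/12$. Hence $N\le N/2+c/8$, that is, $N\le c/4$. \qed

The lemma shows that $W$ is finitely strongly generated, and that Zhu's algebra $A(W)$ is a finite module over its central subalgebra $\C[\omega]$. To determine the $W$-modules we use a dimension count, of the kind familiar from the theory of formal Fourier--Jacobi series (see [BR]).

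Fix $h\in\C$. For $k\ge0$, let $S_k$ be the space of formal series
$$f=z^{-2h-k}\sum_{N\ge0}f_N(\tau)z^N,\qquad f_N\in\M_{N+c/2},$$
with the following property. For each $n$, the coefficient of $q^n$ in $s^{2h+k}f$ is a linear combination of the $2n+k+1$ functions
$$x^{-n-k/2},\ x^{-n-k/2+1},\ \dots,\ x^{n+k/2}.$$
Differentiation in $z$ maps $S_k$ into $S_{k+1}$. Let $E=\C[\wp,\wp',E_4]$, where $E_4$ is the Eisenstein series. This is a polynomial ring on generators of degrees $2,3,4$. By (\ref{wp}), $\bigoplus_kS_k$ is a graded $E$-module.

\begin{lem}\label{count} Any two homogeneous elements of $\bigoplus_kS_k$ are linearly dependent over $E$.
\end{lem}

\pf Let $f\in S_k$ have first nonzero coefficient $f_N$. A nonzero combination of $r$ exponentials vanishes at $z=0$ to order less than $r$. So the coefficient of $q^n$ in $f_N$ is zero whenever $2n+k+1\le N$. Thus
$$\frac{N-k}2\le\frac{N+c/2}{12},\qquad\mbox{that is,}\qquad N\le\frac{6k}5+\frac c{10}.$$
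Summing $\dim\M_{N+c/2}$ over this range gives
$$\dim S_k\le\frac{36}{25}\cdot\frac{k^2}{48}+O(k).$$
The degree $k$ part of $E$ has dimension $k^2/48+O(k)$. Since $36/25<2$, the lemma follows by taking $k$ large. \qed

\begin{lem}\label{tate} Let $u$ lie in the field of fractions of $E$. Suppose that $(x-1)u=\sum_{n\ge0}p_n(x)q^n$, where $p_n$ is a Laurent polynomial with exponents of absolute value at most $n+1$. Then $\sum_np_n(1)q^n=0$.
\end{lem}

\pf We work on the Tate curve over a completed algebraic closure of $\C((q))$ [Si, Chapter V]. The given series converges on the annulus $|q|<|x|<|q|^{-1}$. The series (\ref{wp}) and its derivative converge there too, away from $x=1$, and they uniformize the curve. The annulus maps onto the curve. So $u$ is a rational function on an elliptic curve whose only possible pole is a simple pole at the origin. Its residue is therefore zero. \qed

\begin{lem}\label{mod} Let $M=\bigoplus_{n\ge0}M_{h+n}$ be an ordinary $W$-module with $M_h\ne0$. Then $h=0$ and $L(-1)M_0=0$.
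\end{lem}

\pf Let $M'$ be the contragredient module. Skew symmetry and duality [FHL] give an intertwining operator $\Y$ of type $\binom W{M\,M'}$ such that
\begin{equation}\label{lead}
(\1,\Y(m,z)m')=z^{-2h}\langle m',e^{L(-1)/z}m\rangle\qquad(m\in M_h).
\end{equation}
Take $m\in M_h$ and $m'\in M'_{h+b}$, where $b$ is $0$ or $1$, and put
$$f=Z(\Y(m,z)m').$$
We claim that $f\in S_b$. The condition on the coefficients $f_N$ is property (M). For the other condition, (\ref{coord}) gives
$$f=\eta^c\,x^h\,\tr\,o\big(\Y(m,y)\Phi m'\big)\,q^{L(0)-c/24},\qquad y=x-1 .$$
By skew symmetry, the trace on $W_n$ equals
$$G_n=\sum_i\big(e^{L(1)}e^i,\ Y(e_i,-1)\Y(m,y)\Phi m'\big).$$
As $m$ has lowest weight, $(e_i)_jm=0$ for $j\ge n$. So $Y(e_i,w)$ commutes with $\Y(m,y)$ after multiplication by $(w-y)^n$, which at $w=-1$ is $\pm x^n$.

In the given order, $x^nG_n$ involves no power of $y$ below $y^{-2h-b}$, because $W$ has no negative weights. In the opposite order it involves no power above $y^{2n-2h}$, because $e^{L(1)}e^i\in W_{\le n}$ and the weights of $M'$ lie in $h+\Z_{\ge0}$. Hence $y^{2h+b}x^nG_n$ is a polynomial in $x$ of degree at most $2n+b$. Since $s=x^{-1/2}y$, the claim follows.

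First take $b=0$ and $\langle m',m\rangle=1$. Then $s^{2h}f=1+\sum_{n\ge1}r_n(x)q^n$, where $r_n$ has exponents between $-n$ and $n$. By Lemma \ref{count}, $u=\partial_zf/f$ lies in the field of fractions of $E$. Moreover,
$$u=-h\,\frac{x+1}{x-1}+\sum_{n\ge1}u_n(x)q^n,$$
where $u_n$ also has exponents between $-n$ and $n$. Lemma \ref{tate} gives $h=0$.

Now take $b=1$. Since $h=0$, we have $Z(\1)\in S_0$. By Lemma \ref{count}, $u=f/Z(\1)$ lies in the field of fractions of $E$, and it satisfies the hypothesis of Lemma \ref{tate}. By (\ref{lead}), its residue is $\langle m',L(-1)m\rangle$. So this number vanishes for all $m'\in M'_1$. \qed

We finish the proof of Proposition \ref{conv}. Recall from [L] that if a nonzero vector $m$ in a $W$-module is killed by $L(-1)$, then $a_jm=0$ for all $a\in W$ and $j\ge0$, and $m$ generates a copy of $W$. Also, since $W$ is finitely strongly generated, an admissible module generated by a finite-dimensional top level has finite-dimensional homogeneous subspaces.

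Every simple $A(W)$-module is finite-dimensional, so it is the top level of an ordinary module. By Lemma \ref{mod} it is $W_0$. As $A(W)$ is finite over $\C[\omega]$, it follows that $\omega$ is nilpotent in $A(W)$. So $A(W)$ is a finite-dimensional local algebra.

Suppose that $A(W)\ne\C$. Then $A(W)$ has a nonsplit two-dimensional module, with basis $m_0,m$ and submodule $\C m_0$. Let $M$ be an admissible $W$-module generated by this top level, and let $M^0$ be the submodule generated by $m_0$. Both $M^0$ and $M/M^0$ are ordinary. By Lemma \ref{mod}, $M^0\cong W$ and $L(-1)m\in M^0$. Since $L(1)W_1=0$, we get
$$2L(0)m=L(1)L(-1)m=0 .$$
So $M$ is itself ordinary, and Lemma \ref{mod} gives $L(-1)m=0$. Then $\C m$ is an $A(W)$-submodule, which is a contradiction. Hence $A(W)=\C$.

Dong, Gao, Ren and Zhu proved that a self-dual, finitely strongly generated VOA whose Zhu algebra is finite-dimensional and semisimple is strongly rational [DGRZ, Corollary 3]. So $W$ is strongly rational. Since $A(W)=\C$, it is holomorphic. \qed

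\section{Further comments}

We first show that Theorems \ref{t2} and \ref{t3} fail for general self-dual VOAs. Give the Lie algebra $sl_2\ltimes sl_2^*$ its natural invariant form, and multiply its bracket by $\epsilon\in\C$. Let $V^\epsilon$ be the corresponding universal affine vertex algebra at level one. It has a Sugawara conformal vector, and $V^0$ is the Heisenberg VOA of rank $6$.

For $\epsilon\ne0$, scaling $sl_2$ by $\epsilon$ and $sl_2^*$ by $\epsilon^{-1}$ gives an isomorphism $V^\epsilon\to V^1$. In monomial bases it has determinant one on each weight space. So the Gram determinants do not depend on $\epsilon\neq0$, and by continuity they agree with those of $V^0$. In particular $V^1$ is self-dual. In the same way, $Z_g(V^1)=Z_g(V^0)$ for all $g$. But $V^1\not\cong V^0$, as their weight one Lie algebras differ. By Proposition \ref{rec}, $P(V^1)$ is not simple.

Propositions \ref{rec} and \ref{deg} describe this phenomenon completely. The degeneration $\gr V$ is unique up to isomorphism, and two self-dual VOAs have the same partition functions if and only if their degenerations are isomorphic.

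Next, Theorem \ref{t1} computes Galois closures. Let $U$ be any unitary sub VOA of a unitary VOA $V$, and let $K$ be the group of unitary automorphisms which fix $U$ pointwise. Then $V^K$ is generated by $U$ and the Casimir vectors. Indeed, the subalgebra so generated is unitary, and the unitary automorphisms which fix it are exactly those in $K$. In particular, a unitary VOA has no nontrivial automorphism if and only if its Casimir vectors generate it.

For self-dual $V$, Theorem \ref{t1} also explains the orthogonality hypothesis in [DM2]. If $K$ is a compact Lie group of automorphisms, then the simple sub VOAs containing $V^K$ correspond to all reductive subgroups of its complexification (compare [CGG]). When $K$ is connected and nonabelian, these include tori which are not complexifications of subgroups of $K$. So the hypothesis cannot be dropped from a correspondence with the subgroups of $K$.

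Finally, we have not proved Theorems \ref{t2} and \ref{t3} for strongly rational VOAs which are neither unitary nor holomorphic. By Lemma \ref{split}, it would be enough to show that $\gr V$ is again strongly rational. The counts in Section 5 use modular forms of level one, and they do not extend directly to that case.

\end{document}
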